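\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\he}{\widehat{\eta}}
\newcommand{\E}{\mathbb{E}_q}
\newcommand{\F}{\mathcal{F}}
\newcommand{\MT}{\mathcal{M}_q}
\newcommand{\PS}{\mathcal{P}}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\eps}{\epsilon}
\newcommand{\ov}{\overline}

\title{The 1-level density of $\Gamma_1(q)$ $L$-functions with support up to $10/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F66, 11M50 (primary), 11F67, 11L05, 11N35 (secondary)}
\keywords{Low-lying zeros, newforms with nebentypus, large sieve, non-vanishing, ratios conjecture}

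\begin{document}

\begin{abstract}
We compute the 1-level density of the family of weight $k$ newforms of level $q$ with primitive nebentypus, the degree two counterpart of the family of Dirichlet characters modulo $q$. With no unproved hypothesis, we obtain the predicted main and lower-order terms, with a power saving, when the Fourier transform of the test function is supported in $(-3,3)$. For almost all prime levels we reach $(-10/3,10/3)$. The largest support previously known in this family was $(-8/3,8/3)$, under GRH. We deduce that, under GRH, asymptotically at least $2/3$ of the central values are non-zero for every level, and at least $7/10$ for almost all prime levels. The main ingredients are two bilinear inequalities for Hecke eigenvalues in which neither factor is conjugated.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the low-lying zeros of the $L$-functions attached to cusp forms on $\Gamma_1(q)$. Our aim is to test the conjectures of Katz and Sarnak and the Ratios Conjecture well outside the interval $[-2,2]$, for individual conductors and unconditionally. We state the main theorems here. Earlier work is discussed in \S\ref{sec:background}, and further results are given in \S\ref{sec:uncond} and \S\ref{sec:GRH}.

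Fix an integer $k\geq 2$, and let $q\not\equiv 2 \bmod 4$ be large; for the remaining $q$ there are no primitive characters. Let $\F(q)$ be the set of normalized newforms $f$ of weight $k$ and level $q$ whose nebentypus $\chi_f$ is primitive modulo $q$. This family has $q^{2+o(1)}$ members, all of conductor $q$. Let $\eta$ be a real even function such that $\he(u)=\int\eta(y)e^{-2\pi iuy}dy$ is smooth and compactly supported. Writing the non-trivial zeros of $L(s,f)$ as $\frac12+i\gamma_f$, where $\gamma_f$ need not be real, we put
\begin{equation}
D(f;\eta):=\sum_{\gamma_f}\eta\Big(\gamma_f\frac{\log q}{2\pi}\Big),\qquad
D_{1;q}(\eta):=\frac{\sum_{f\in\F(q)}\omega_fD(f;\eta)}{\sum_{f\in\F(q)}\omega_f}.
\end{equation}
Here $\omega_f:=\Gamma(k-1)(4\pi)^{1-k}\langle f,f\rangle^{-1}$ is the usual harmonic weight, the Petersson norm being taken on $\Gamma_0(q)$.

Fiorilli and Miller \cite{FM} studied the corresponding statistic for Dirichlet characters. Besides finding a term which the Ratios Conjecture does not see, they showed how conjectures on primes in arithmetic progressions, going beyond GRH, would carry the support past $[-2,2]$. Drappeau, Pratt and Radziwi{\l}{\l} \cite{DPR} later reached $2+\frac{50}{1093}$ unconditionally, after a smooth average over the modulus. We show that in degree two much more can be proved.
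\begin{itemize}
\item For every level, the support may be taken in $(-3,3)$.
\item For almost every prime level, it may be taken in $(-\frac{10}3,\frac{10}3)$.
\end{itemize}
The previous record for this family is the support $(-\frac83,\frac83)$, obtained by Paul \cite{Pa} under GRH. To our knowledge, no unconditional result beyond $[-2,2]$ was available for any family of cusp forms on $\mathrm{GL}(2)$.

We first record the expected answer.\footnote{For fixed $m$ and $\ell$, the family average of $\lambda_f(m)\chi_f(\ell)$ tends to $0$ unless $m=\ell=1$, and the recipe of \cite{CFZ} discards the terms carrying a root number. Only the conductor and the gamma factor survive.}

\begin{conjecture}[Ratios Conjecture]\label{conj}
For every $\eta$ as above there is a $\delta>0$ such that $D_{1;q}(\eta)=\MT(\eta)+O(q^{-\delta})$, where
\begin{equation}\label{eq:MT}
\MT(\eta):=\he(0)\bigg(1-\frac{\log(4\pi^2)-2\frac{\Gamma'}{\Gamma}(\frac k2)}{\log q}\bigg)+2\int_0^\infty\frac{\he(0)-\he(t)}{q^{kt/2}(1-q^{-t})}\,dt.
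\end{equation}
\end{conjecture}

Since $\MT(\eta)=\he(0)+O(1/\log q)$, this refines the Katz--Sarnak prediction of unitary symmetry. Our main results are the following.

\begin{theorem}\label{thm:every}
Suppose that $\he$ is supported in $[-\sigma,\sigma]$, where $\frac32\leq\sigma<3$. Then for all large $q\not\equiv2\bmod4$,
\begin{equation}
D_{1;q}(\eta)=\MT(\eta)+O\big(q^{\frac\sigma3-1+\eps}\big).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:almost}
Suppose that $\he$ is supported in $[-\sigma,\sigma]$, where $3\leq\sigma<\frac{10}3$. Then for large $Q$,
\begin{equation}
\sum_{\substack{Q<q\leq2Q\\ q\text{ prime}}}\big|D_{1;q}(\eta)-\MT(\eta)\big|\ \ll\ Q^{1-\frac{10-3\sigma}8+\eps}.
\end{equation}
\end{theorem}

Because of the absolute values, Theorem \ref{thm:almost} is a statement about individual levels. For any $\delta<(10-3\sigma)/16$, the error is $O(q^{-\delta})$ for all but $O(Q^{1-\delta})$ of the primes $q\in(Q,2Q]$. Under GRH the two theorems give the non-vanishing proportions $2/3$ and $7/10$, with no weights; see Corollary \ref{cor:nonvanishing}. They say nothing new about Dirichlet $L$-functions themselves, and in particular we do not settle the conjectures made in \cite{FM}.

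Here is an outline of the proofs, for prime $q$. Heath-Brown's identity and the functional equation reduce the prime sum to bilinear forms in the family average of $\lambda_f(m)\lambda_f(n)$, with $m\leq M$ and $n\leq N$. We write $\lambda_f(n)=\chi_f(n)\ov{\lambda_f(n)}$ before applying the Petersson formula. The sum over the nebentypus then restricts the variable $d$ of the Kloosterman sum $\sum_de((md+n\ov d)/c)$ to the class $d\equiv\pm n\bmod q$. Each fraction $d/c$ thus meets only one or two residue classes of $n$, and the additive large sieve bounds the norm of the bilinear form by essentially $(M+N)^{1/2}q^{-1}+(MN)^{1/2}q^{-3/2}$. This leads to the support $3$.

To go further we let $q$ vary and write $c=qt$. For fixed $t$, and $n$ small compared with $q$, the same congruence forces $d/c$ to be close to a fraction of denominator $t$, whatever the value of $q$. These arcs overlap little as $t$ varies, so that the different $t$ can be separated cheaply. For a single $t$, the interaction between two levels is a complete exponential sum modulo $t$, to which Weil's bound applies. This leads to the support $10/3$.

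In \S\ref{sec:sums} we give the explicit formula, the trace formula, the decomposition of the prime sum and the two estimates for Kloosterman sums. Theorems \ref{thm:every} and \ref{thm:almost} are proved in \S\ref{sec:every} and \S\ref{sec:almost}, and the consequences of GRH in \S\ref{sec:proofGRH}.

\section{Background and New Results}

\subsection{Background and Previous Results}\label{sec:background}

Katz and Sarnak \cite{KS} conjectured that the zeros near the central point in a family of $L$-functions are modelled by the eigenvalues near $1$ in a classical compact group. The Ratios Conjecture of Conrey, Farmer and Zirnbauer \cite{CFZ} supplies the lower-order terms. The strength of a theorem in this direction is measured by the support allowed for $\he$. In a unitary family, support $(-\sigma,\sigma)$ and GRH imply that a proportion at least $1-1/\sigma$ of the central values are non-zero.

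For Dirichlet characters of a given modulus, orthogonality gives the support $[-2,2]$ (see \cite{HR,FM}). The extension in \cite{DPR} uses the dispersion method and sums of Kloosterman sums, and depends on cancellation in the average over the modulus.

For newforms with trivial nebentypus, Iwaniec, Luo and Sarnak \cite{ILS} obtained $(-2,2)$ under GRH. The unconditional range was enlarged within $(-2,2)$ in \cite{DFS,CDFMS1}, and for Maass forms the whole of this interval was reached in \cite{CDFMS2}. With a smooth average over the level, and under GRH, Baluyot, Chandee and Li \cite{BCL} obtained $(-4,4)$, and Chandee, Li and Milinovich \cite{CLM} obtained $(-3,3)$ for each sign separately.

The large sieve for $\Gamma_1(q)$ was worked out by Iwaniec and Li \cite{IL}. They evaluate the Hermitian form with kernel the average of $\lambda_f(m)\ov{\lambda_f(n)}$, and we share their starting point, the Petersson formula summed over the nebentypus (see also \cite{CL}). Paul's theorem \cite{Pa} gives the non-vanishing proportion $5/8$ under GRH. Without GRH, mollifiers have given the harmonic proportions $1/3$ (Djankovi\'c \cite{Dj}) and $1/2$ (Zhou \cite{Zh}) for prime level and odd weight. The strategy of replacing GRH by Heath-Brown's identity \cite{HB} and bilinear estimates is that of \cite{DPR}; our bilinear estimates are of a different kind.

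We note that \cite{CDFMS2} reports a very recent announcement of a proof of the Riemann Hypothesis for Dirichlet $L$-functions. Nothing below depends on it.

\subsection{Unconditional Results}\label{sec:uncond}

We normalize the Hecke eigenvalues so that
\[
L(s,f)=\sum_{n\geq1}\frac{\lambda_f(n)}{n^s}=\prod_p\Big(1-\frac{\lambda_f(p)}{p^s}+\frac{\chi_f(p)}{p^{2s}}\Big)^{-1},
\]
and we let $\Lambda_f(n)$ be the coefficients of $-L'/L(s,f)$. The prime sum and the family average are
\begin{equation}
\PS(f;\eta):=\sum_{n\geq1}\frac{\Lambda_f(n)}{\sqrt n}\,\he\Big(\frac{\log n}{\log q}\Big),\qquad
\E[X]:=\frac2{\phi^*(q)}\sum_{f\in\F(q)}\omega_fX(f),
\end{equation}
where $\phi^*(q)\gg q^{1-\eps}$ is the number of primitive characters modulo $q$. We allow a twist, which will serve to remove the weights. For $a\geq1$ put
\begin{equation}
\PS_q(a):=\E\big[\lambda_f(a^2)\ov{\chi_f}(a)\PS(f;\eta)\big].
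\end{equation}

\begin{theorem}\label{thm:twisted}
Suppose that $\he$ is supported in $[-\sigma,\sigma]$.
\begin{enumerate}
\item If $\frac32\leq\sigma<3$ and $a\leq q^{1/2}$, then $\PS_q(a)\ll a^3q^{\frac\sigma3-1+\eps}$.
\item If $3\leq\sigma<\frac{10}3$ and $a\leq Q^{(10-3\sigma)/9}$, then
\[
\sum_{\substack{Q<q\leq2Q\\q\text{ prime}}}|\PS_q(a)|\ \ll\ a^3Q^{1-\frac{10-3\sigma}8+\eps}.
\]
\end{enumerate}
\end{theorem}

Theorems \ref{thm:every} and \ref{thm:almost} correspond to $a=1$. The underlying bilinear inequalities, Propositions \ref{prop:single} and \ref{prop:average}, hold for general bounded coefficients.

\subsection{Results under GRH}\label{sec:GRH}

Here GRH means the Riemann Hypothesis for $L(s,f)$ and $L(s,\mathrm{Ad}f)$, for all $f\in\F(q)$. Define the unweighted density
\[
D^{\rm nat}_{1;q}(\eta):=\frac1{|\F(q)|}\sum_{f\in\F(q)}D(f;\eta).
\]

\begin{theorem}\label{thm:natural}
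Assume GRH. Then Theorems \ref{thm:every} and \ref{thm:almost} hold for $D^{\rm nat}_{1;q}(\eta)$, with the respective bounds $O(q^{-\delta})$ and $O(Q^{1-\delta})$ for some $\delta=\delta(\sigma)>0$.
\end{theorem}

\begin{corollary}\label{cor:nonvanishing}
Assume GRH and fix $\eps>0$.
\begin{enumerate}
\item For all large $q\not\equiv2\bmod4$, the average of $\mathrm{ord}_{s=1/2}L(s,f)$ over $\F(q)$ is at most $\frac13+\eps$. In particular $L(\frac12,f)\neq0$ for at least $(\frac23-\eps)|\F(q)|$ forms $f\in\F(q)$.
\item There is a $\delta>0$ such that, for all but $O(Q^{1-\delta})$ primes $q\leq Q$, the constants $\frac13$ and $\frac23$ may be replaced by $\frac3{10}$ and $\frac7{10}$.
\item For all large primes $q$, the Jacobian $J_1(q)$ has a quotient over $\mathbb Q$ of dimension at least $(\frac23-\eps)\dim J_1(q)$ with finitely many rational points. For almost all primes $q$, $\frac23$ may be replaced by $\frac7{10}$.
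\end{enumerate}
\end{corollary}

\section{The Explicit Formula and Needed Sums}\label{sec:sums}

We write $e(y)=e^{2\pi iy}$, $\|y\|$ for the distance from $y$ to $\mathbb Z$, $\|\alpha\|_2$ for the $\ell^2$ norm of a sequence, and $\tau(n)$ for the divisor function. The number $\eps>0$ is small and may change from line to line. Implied constants may depend on $k$, $\eta$, $\sigma$ and $\eps$.

We use the following standard facts (see \cite[Chapter 14]{IK} and \cite{Li}). If $\chi$ is primitive modulo $q$, the newforms are an orthogonal basis of $S_k(\Gamma_0(q),\chi)$. For $f\in\F(q)$ we have $|\lambda_f(n)|\leq\tau(n)$, $|\lambda_f(p)|=1$ for $p\mid q$, and
\begin{align}
\lambda_f(m)\lambda_f(n)&=\sum_{g\mid(m,n)}\chi_f(g)\lambda_f(mn/g^2)&&\text{for all }m,n,\label{eq:hecke}\\
\lambda_f(n)&=\chi_f(n)\ov{\lambda_f(n)}&&\text{for }(n,q)=1.\label{eq:adjoint}
\end{align}
The function $\Lambda(s,f)=(\sqrt q/2\pi)^s\Gamma(s+\frac{k-1}2)L(s,f)$ is entire, and equals $\Lambda(1-s,\ov f)$ up to a constant of modulus one.

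\subsection{The Explicit Formula}

\begin{proposition}\label{prop:explicit}
For $f\in\F(q)$ we have
\begin{equation}
D(f;\eta)=\MT(\eta)-\frac2{\log q}\,\Re\,\PS(f;\eta).
\end{equation}
\end{proposition}

\begin{proof}
The explicit formula \cite[Theorem 5.12]{IK} gives this identity with
\[
\frac1{\log q}\int_{\mathbb R}\eta(y)\bigg(\log\frac q{4\pi^2}+2\,\Re\,\frac{\Gamma'}{\Gamma}\Big(\frac k2+\frac{2\pi iy}{\log q}\Big)\bigg)dy
\]
in place of $\MT(\eta)$. We insert
\[
\frac{\Gamma'}\Gamma\Big(\frac k2+iv\Big)=\frac{\Gamma'}\Gamma\Big(\frac k2\Big)+\int_0^\infty\frac{e^{-ku/2}(1-e^{-ivu})}{1-e^{-u}}\,du,
\]
integrate over $y$, and substitute $u=t\log q$ to get \eqref{eq:MT}.
\end{proof}

\subsection{The Trace Formula Averaged over the Nebentypus}

For $w\mid c$ define the restricted Kloosterman sum
\begin{equation}
\Kl(m,n;c;u,w):=\sum_{\substack{d\bmod c,\ (d,c)=1\\d\equiv u\bmod w}}e\Big(\frac{md+n\ov d}c\Big).
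\end{equation}
In terms of classical Kloosterman sums it equals $w^{-1}\sum_{y\bmod w}e(-yu/w)S(m+yc/w,n;c)$, so Weil's bound gives
\begin{equation}\label{eq:weil}
|\Kl(m,n;c;u,w)|\leq\tau(c)(n,c)^{1/2}c^{1/2}.
\end{equation}

\begin{proposition}\label{prop:trace}
Put $\kappa_\pm(w):=(\pm1)^k\mu(q/w)\phi(w)/\phi^*(q)$, so that $\kappa_\pm(w)\ll wq^{-1+\eps}$. For $m,n\geq1$ and $(u,q)=1$, the average $\E[\lambda_f(m)\ov{\lambda_f(n)}\chi_f(u)]$ equals
\begin{equation}\label{eq:trace}
\sum_{w\mid q}\sum_\pm\kappa_\pm(w)\bigg(\mathbf 1_{m=n}\mathbf 1_{u\equiv\pm1\bmod w}+2\pi i^{-k}\sum_{c\equiv0\bmod q}\frac{\Kl(m,n;c;\pm u,w)}cJ_{k-1}\Big(\frac{4\pi\sqrt{mn}}c\Big)\bigg).
\end{equation}
\end{proposition}

\begin{proof}
For primitive $\chi$ with $\chi(-1)=(-1)^k$, the Petersson formula \cite[Proposition 14.5]{IK}, which is valid for all $k\geq2$, reads
\[
\sum_{\chi_f=\chi}\omega_f\lambda_f(m)\ov{\lambda_f(n)}=\mathbf 1_{m=n}+2\pi i^{-k}\sum_{c\equiv0\bmod q}\frac1cJ_{k-1}\Big(\frac{4\pi\sqrt{mn}}c\Big)\sum_{\substack{d\bmod c\\(d,c)=1}}\ov\chi(d)e\Big(\frac{md+n\ov d}c\Big).
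\]
Multiply by $\chi(u)$ and sum over $\chi$, detecting the parity by $\frac12(1+(-1)^k\chi(-1))$. For $(v,q)=1$, the sum of $\chi(v)$ over all primitive $\chi$ is $\sum_{w\mid(q,v-1)}\mu(q/w)\phi(w)$, and \eqref{eq:trace} follows.
\end{proof}

From \eqref{eq:weil} and $J_{k-1}(y)\ll y$ we obtain in particular
\begin{equation}\label{eq:mass}
\E[1]=1+O(q^{-1+\eps}),\qquad\E[\lambda_f(m)\chi_f(u)]\ll m^{1/2}q^{-3/2+\eps}\quad(m>1).
\end{equation}

\begin{remark}[Separation of variables]\label{rem:separate}\normalfont
We will sum \eqref{eq:trace} against $\alpha_m\beta_n$, with $m\leq M_0$, $n\leq N_0$ and $M_0,N_0\leq q^{10}$. By the same two bounds, the terms with $c>q^{100}$ contribute $O(q^{-20}\|\alpha\|_2\|\beta\|_2)$, and we discard them. For $0<\theta<1$ the integral
\[
J_{k-1}(y)=\frac1{2\pi i}\int_{\Re s=-\theta}2^{s-1}\frac{\Gamma(\frac{k-1+s}2)}{\Gamma(\frac{k+1-s}2)}\,y^{-s}ds
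\]
converges absolutely, the quotient of gamma functions being $\ll_\theta(1+|s|)^{-1-\theta}$. In a range $Z<c\leq4Z$ we take $\theta=\eps$ if $Z\leq\sqrt{M_0N_0}$, and $\theta=1-\eps$ otherwise. For the purpose of an upper bound, the factor $c^{-1}J_{k-1}(4\pi\sqrt{mn}/c)$ may then be replaced by
\begin{equation}\label{eq:Xi}
q^\eps\,\Xi/Z,\qquad\text{where }\ \Xi:=\min\big(1,\sqrt{M_0N_0}/Z\big).
\end{equation}
The cost is that $\alpha_m$, $\beta_n$ and the term indexed by $c$ get multiplied by $(m/M_0)^{-s/2}$, $(n/N_0)^{-s/2}$ and $(Z/c)^{1-s}$ respectively. All three have modulus at most $1$.
\end{remark}

\subsection{Decomposition of the Prime Sum}

A \emph{Hecke polynomial of length $M\geq1$} is an expression
\begin{equation}
A(f)=\sum_{m\ell^2\leq M}\alpha(m,\ell)\frac{\lambda_f(m)\chi_f(\ell)}{\ell\sqrt m}
\end{equation}
whose coefficients $\alpha(m,\ell)$ do not depend on $f$. Its \emph{norms} are the integers $m\ell^2$ for which $\alpha(m,\ell)\neq0$. By \eqref{eq:hecke}, a product of Hecke polynomials of lengths $M_1$ and $M_2$ is a Hecke polynomial of length $M_1M_2$. Each of its norms is a product of norms of the two factors. Its coefficient at $(m,\ell)$ is a sum of at most $\tau(m\ell^2)^5$ products of coefficients of the factors, formed by a rule which does not depend on $q$.

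\begin{lemma}\label{lem:decomp}
Let $\he$ be supported in $[-\sigma,\sigma]$ with $\sigma\leq\frac{10}3$. Let $Q$ be large and put $Y:=Q^{1+3\eps}$. For $Q<q\leq2Q$ and $f\in\F(q)$, the sum $\PS(f;\eta)$ is, up to an error $O(Q^{-10})$, a linear combination with bounded coefficients of $O((\log Q)^8)$ integrals
\begin{equation}\label{eq:decomp}
\frac{\log q}{2\pi}\int_{|v|\leq Q^\eps}\eta\Big(\frac{v\log q}{2\pi}\Big)P_1(f)\cdots P_r(f)\,dv,\qquad r\leq8.
\end{equation}
Here $P_i$ is a Hecke polynomial of length $Y_i\leq Y$, with coefficients $O(\log Q)$ depending on $v$. Moreover $Y_1\cdots Y_r\leq2^{20}Q^\sigma$, and $1$ is not a norm of $P_1$. Neither the linear combination nor the coefficients of the $P_i$ depend on $q$.
\end{lemma}

\begin{proof}
The coefficients of $1/L(s,f)$ are $\mu_f(n)=\sum_{m\ell^2=n}\mu(m)\mu^2(m\ell)\lambda_f(m)\chi_f(\ell)$. With $L=L(s,f)$ and $H=\sum_{n\leq Q}\mu_f(n)n^{-s}$, Heath-Brown's identity is
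\[
-\frac{L'}L=\sum_{j=1}^4(-1)^{j-1}\binom4j(-L')L^{j-1}H^j-\frac{L'}L(1-LH)^4.
\]
The last term has no coefficients with $n\leq Q^4$, so it does not contribute to $\PS(f;\eta)$. In each of the $r=2j$ variables $n_i$ of the $j$th term we insert a partition of unity $\sum_{X}V(n_i/X)=1$, where $X=1,2,4,\dots$ and $V$ is smooth and supported in $(\frac12,2)$. Put $Y_i=2X_i$. Since $n_i>Y_i/4$ and $n_1\cdots n_r\leq q^\sigma$, only boxes with $Y_1\cdots Y_r\leq2^{20}Q^\sigma$ occur. In these we separate the variables by
\[
\he\Big(\frac{\log n}{\log q}\Big)=\frac{\log q}{2\pi}\int_{\mathbb R}\eta\Big(\frac{v\log q}{2\pi}\Big)n^{-iv}dv.
\]
The range $|v|>Q^\eps$ is negligible, because $\eta$ decays rapidly and each resulting factor $P_i(f)$ is $O(Q^3)$. We let $P_1$ be the factor coming from $-L'$, which has no term with $n=1$.

The factors coming from $H$ have $Y_i\leq4Q\leq Y$. Every other factor is a combination, with coefficients $O(\log Q)$, of at most two sums
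\[
\sum_n\frac{\lambda_f(n)}{n^{1/2+iv}}W\Big(\frac nX\Big)=\frac1{2\pi i}\int_{\Re s=1}L(\tfrac12+iv+s,f)\widetilde W(s)X^sds,
\]
where $W(y)$ is $V(y)$ or $V(y)\log y$, and $\widetilde W$ is its Mellin transform. Move the contour to $\Re s=-\nu$ with $\nu$ large. By the functional equation this sum is $\ll_\nu(q(1+|v|)^2/X)^\nu$, which is $\ll_\nu Q^{-\eps\nu}$ if $2X>Y$. The boxes with some $Y_i>Y$ may therefore be dropped.
\end{proof}

\subsection{Technical Estimates}

In both of the following lemmas the restriction on $d$ moves with $n$. This is the source of all our savings.

\begin{lemma}\label{lem:single}
Let $M,N\geq1$, $w\mid r$ and $u\in\mathbb Z$, and let $|\gamma_c|\leq1$. For any complex $\alpha_m$ and $\beta_n$,
\begin{multline}
\bigg|\sum_{\substack{Z<c\leq2Z\\r\mid c}}\gamma_c\sum_{m\leq M}\sum_{n\leq N}\alpha_m\beta_n\Kl(m,n;c;un,w)\bigg|^2\\
\ll\ \|\alpha\|_2^2\,\|\beta\|_2^2\,\Big(M+\frac{Z^2}r\Big)\sum_{\substack{Z<c\leq2Z\\r\mid c}}\frac{c+N(w,c/w)}w.
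\end{multline}
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality the left side is at most $\Sigma_1\Sigma_2$, where
\[
\Sigma_1=\sum_c\sum_d\Big|\sum_m\alpha_me\Big(\frac{md}c\Big)\Big|^2,\qquad
\Sigma_2=\sum_c\sum_d\Big|\sum_{n:\ un\equiv d\bmod w}\beta_ne\Big(\frac{n\ov d}c\Big)\Big|^2,
\]
and $d$ runs over the reduced classes modulo $c$. The fractions $d/c$ are distinct modulo $1$. As their denominators are multiples of $r$, they are spaced at least $r/(4Z^2)$ apart. The large sieve \cite[Theorem 7.7]{IK} gives $\Sigma_1\ll(M+Z^2/r)\|\alpha\|_2^2$.

In $\Sigma_2$ we may assume $(u,w)=1$. Fix $c$ and the class of $d$ modulo $w$. Then $n$ lies in one class modulo $w$, and different classes of $d$ give different classes of $n$. Also $\ov d=y_0+wy$ with $y_0$ fixed. We extend the sum to all $y\bmod c/w$ and use orthogonality. Since the least common multiple of $w$ and $c/w$ is $c/(w,c/w)$, the contribution of $c$ to $\Sigma_2$ is at most
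\[
\frac cw\sum_{\substack{n\equiv n'\bmod w\\n\equiv n'\bmod c/w}}|\beta_n\beta_{n'}|\ \leq\ \frac cw\Big(1+\frac{N(w,c/w)}c\Big)\|\beta\|_2^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:average}
Let $a$ and $b\neq0$ be integers with $1\leq a<Q$. Let $M,N\geq1$ and $T\geq\frac12$, with $M,N,T,|b|\leq Q^{200}$. Let $|\gamma_{q,t}|\leq1$ be supported on the pairs with $q\in(Q,2Q]$ prime, $t\in(T,2T]$ and $q\nmid bt$. Put
\[
F_t(m):=\sum_q\gamma_{q,t}\sum_{n\leq N}\beta_n\Kl(m,n;qt;\ov abn,q),\qquad
K:=\frac{Q^2T}M,\qquad\delta:=\min\Big(1,\frac{|b|N}Q+\frac TM\Big).
\]
Then
\begin{equation}\label{eq:average}
\sum_{m\leq M}\Big|\sum_tF_t(m)\Big|^2\ll aQ^\eps M(Q+N)T^2\Big(1+K+\delta T\big(1+KT^{-1/2}\big)\Big)\|\beta\|_2^2.
\end{equation}
\end{lemma}

\begin{proof}
Note that only $n$ coprime to $q$ contribute to $F_t(m)$. Fix a Schwartz function $G$ with $|G|\geq1$ on $[0,1]$ and $\widehat G$ supported in $(-\frac14,\frac14)$. By Poisson summation, $G_M(\theta):=\sum_{m\in\mathbb Z}G(m/M)e(m\theta)$ is $O(M)$ and vanishes unless $\|\theta\|<1/(4M)$. Put
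\begin{equation}\label{eq:Phi}
\Phi_t(\theta):=\sum_{m\in\mathbb Z}G\Big(\frac mM\Big)F_t(m)e(-m\theta)=\sum_{q,n}\gamma_{q,t}\beta_n\sum_de\Big(\frac{n\ov d}{qt}\Big)G_M\Big(\frac d{qt}-\theta\Big),
\end{equation}
where $d$ runs over the reduced classes modulo $qt$ with $ad\equiv bn\bmod q$. By Parseval's identity, the left side of \eqref{eq:average} is at most $I:=\int_0^1|\sum_t\Phi_t(\theta)|^2d\theta$.

\smallskip
\emph{Step 1: separating the values of $t$.} In a non-zero term of \eqref{eq:Phi}, choose the integer $d$ so that $|\theta-d/(qt)|<1/(4M)$, and write $ad=bn+qs$. Then
\begin{equation}\label{eq:arc}
|at\theta-s|\leq\Delta:=\frac{|b|N}Q+\frac{aT}M.
\end{equation}
Let $\Omega(\theta)$ be the number of $t\in(T,2T]$ with $\|at\theta\|\leq\Delta$. By the Cauchy--Schwarz inequality, $|\sum_t\Phi_t(\theta)|^2\leq\Omega(\theta)\sum_t|\Phi_t(\theta)|^2$.

If $\Delta\geq\frac12$, then $a\delta\geq\frac12$, and trivially $\Omega(\theta)\ll a\delta T$. Suppose that $\Delta<\frac12$, so that $\Delta\leq a\delta$. Each $t$ counted by $\Omega(\theta)$ then determines the integer $s=s(t,\theta)$ in \eqref{eq:arc}. Fix one such pair $(s,t)$ and let $g$ be the greatest common divisor of $s$ and $t$. For any other such pair $(s',t')$, the integer
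\[
st'-s't=t'(s-at\theta)-t(s'-at'\theta)
\]
is a multiple of $g$ of modulus at most $4\Delta T$. Each of its $O(1+\Delta T/g)$ possible values determines $t'$ modulo $t/g$, which leaves $O(g)$ choices of $t'$. Hence $\Omega(\theta)\ll\Delta T+g$. In both cases
\begin{equation}\label{eq:I}
I\ll a\delta T\,I_1+I_2,
\end{equation}
where
\[
I_1:=\sum_t\int_0^1|\Phi_t(\theta)|^2d\theta,\qquad I_2:=\sum_t\int_0^1\gcd(s(t,\theta),t)\,|\Phi_t(\theta)|^2d\theta,
\]
and $I_2$ is present only when $\Delta<\frac12$.

\smallskip
\emph{Step 2: opening the square.} We expand $|\Phi_t(\theta)|^2$, with variables $q_i,n_i,d_i$ for $i=1,2$. The integral of the two factors $G_M$ is $O(M)$, even after inserting absolute values, and it depends only on $d_1/(q_1t)-d_2/(q_2t)$ modulo $1$. Their product vanishes identically unless this difference is within $1/(2M)$ of an integer. In that case there is a unique $j$ with
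\begin{equation}\label{eq:j}
d_1q_2-d_2q_1\equiv j\bmod q_1q_2t,\qquad|j|<\frac{q_1q_2t}{2M}\leq4K.
\end{equation}
As $(at,q_1q_2)=1$, the congruence in \eqref{eq:j} is equivalent to the pair
\begin{align}
b(n_1q_2-n_2q_1)&\equiv aj\bmod q_1q_2,\label{eq:modq}\\
d_1q_2-d_2q_1&\equiv j\bmod t.\label{eq:modt}
\end{align}
This is so whether or not $q_1=q_2$. Observe that \eqref{eq:modq} does not involve $t$, $d_1$ or $d_2$.

For fixed $n_1$ we count the solutions $(q_1,q_2,n_2,j)$ of \eqref{eq:modq} with $|j|\leq4K$ and $q_i\nmid bn_i$. We claim that
\begin{equation}\label{eq:count}
\text{$O(Q+N)$ solutions have $j=0$,\qquad and $O((Q+N)K)$ have $j\neq0$.}
\end{equation}
Choose $q_2$ and $j$ first. Either $q_1=q_2$, or $q_1$ divides $bn_1q_2-aj$. In the second case this integer is congruent to $bn_2q_1$ modulo $q_2$, so it is non-zero, and it has $O(1)$ prime factors exceeding $Q$. Thus there are $O(1)$ choices of $q_1$. In either case \eqref{eq:modq} now determines $n_2$ modulo $q_2$, which leaves $O(1+N/Q)$ choices. This proves \eqref{eq:count}. By symmetry the same count holds for fixed $n_2$. Consequently, the sum of $|\beta_{n_1}\beta_{n_2}|$ over the solutions of each kind is bounded by $\|\beta\|_2^2$ times the corresponding quantity in \eqref{eq:count}.

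\smallskip
\emph{Step 3: the integral $I_1$.} We have $e(n\ov d/(qt))=e(n\ov{dt}/q)\,e(n\ov{dq}/t)$, and the first factor is determined by $n$, $q$ and $t$. Fix a solution of \eqref{eq:modq}, and substitute $y\equiv d_1q_2\bmod t$ in \eqref{eq:modt}. Up to a factor of modulus one, the sum over $d_1$ and $d_2$ is
\[
\mathfrak K_t:=\sum_{\substack{y\bmod t\\(y(y-j),t)=1}}e\bigg(\frac{u_1\ov y-u_2\ov{(y-j)}}t\bigg),\qquad u_1\equiv n_1q_2\ov{q_1},\quad u_2\equiv n_2q_1\ov{q_2}\bmod t.
\]
For $j=0$ we use $\sum_t|\mathfrak K_t|\ll T^2$. Let $j\neq0$. By the Chinese Remainder Theorem, $\mathfrak K_t$ is a product of sums of the same shape to prime power moduli, with $u_1$ and $u_2$ multiplied by units. If $p\parallel t$ and $p\nmid jn_1$, the substitution $z=1-j\ov y$ turns the numerator into $\ov j(u_1+u_2-u_1z-u_2\ov z)$, with $z\not\equiv0,1\bmod p$. By Weil's bound the factor at $p$ is then at most $2\sqrt p+1\leq3\sqrt p$ in modulus. Bounding the other factors trivially, we get
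\[
\mathfrak K_t\ll Q^\eps(t\,t_1t_2)^{1/2},
\]
where $t_1$ is the product of the primes $p\parallel t$ dividing $jn_1$, and $t_2$ is the squarefull part of $t$. At most $2T/(t_1t_2)$ values of $t$ have given $t_1$ and $t_2$, and the sum of $t_2^{-1/2}$ over squarefull $t_2\leq2T$ is $O(\log Q)$. Hence $\sum_t|\mathfrak K_t|\ll Q^\eps T^{3/2}$. With Step 2 this gives
\begin{equation}\label{eq:I1}
I_1\ll Q^\eps M(Q+N)\big(T^2+KT^{3/2}\big)\|\beta\|_2^2.
\end{equation}

\smallskip
\emph{Step 4: the integral $I_2$.} Here we bound every term in absolute value. On the support of a term we have $s(t,\theta)\equiv(ad_1-bn_1)/q_1\bmod at$. For a fixed solution of \eqref{eq:modq}, different $d_1$ give different classes of $s$ modulo $at$, and $d_2$ is determined by $d_1$ through \eqref{eq:modt}. The sum of the weight over $d_1$ and $d_2$ is therefore at most $\sum_{s\bmod at}\gcd(s,t)\leq at\tau(t)$. With Step 2 this gives
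\begin{equation}\label{eq:I2}
I_2\ll aQ^\eps M(Q+N)T^2(1+K)\|\beta\|_2^2.
\end{equation}
The lemma follows from \eqref{eq:I}, \eqref{eq:I1} and \eqref{eq:I2}.
\end{proof}

\section{Results for Every Level (Theorems \ref{thm:every} and \ref{thm:twisted}(1))}\label{sec:every}

The parameter $h$ in the next proposition will be needed only in \S\ref{sec:almost}.

\begin{proposition}\label{prop:single}
Let $A$ and $B$ be Hecke polynomials of lengths $M$ and $N$, where $N\leq M\leq q^4$, with coefficients of modulus at most $1$. Let $a\geq1$, and let $h\leq q$ be a positive integer all of whose prime factors divide $q$. If $h=1$, assume that $a^2$ is not the product of a norm of $A$ and a norm of $B$. Then
\begin{equation}
\E\Big[\ov{\chi_f}(a)\frac{\lambda_f(h)}{\sqrt h}A(f)B(f)\Big]\ll q^\eps\bigg(\frac aq+\frac{M^{1/2}}q+\frac{(MN)^{1/2}}{q^{3/2}}\bigg).
\end{equation}
\end{proposition}

\begin{proof}
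Write the variables of $A$ as $(m',\ell_1)$ and those of $B$ as $(n_0n,\ell_2)$, where $n_0\mid q^\infty$ and $(n,q)=1$. Put $\ell=\ell_1\ell_2$. We may assume that $(a\ell,q)=1$. By \eqref{eq:hecke} and \eqref{eq:adjoint},
\[
\lambda_f(h)\lambda_f(m')\lambda_f(n_0n)=\lambda_f(m)\ov{\lambda_f(n)}\chi_f(n),\qquad m:=hn_0m'.
\]
For fixed $\ell_1$, $\ell_2$ and $n_0$ we are thus left with $\ell^{-1}$ times
\begin{equation}\label{eq:bilinear}
\sum_{m\leq M_0}\sum_{\substack{n\leq N_0\\(n,q)=1}}\alpha_m\beta_n\,\E\big[\lambda_f(m)\ov{\lambda_f(n)}\chi_f(\ov a\ell n)\big],\qquad M_0:=\frac{hn_0M}{\ell_1^2},\quad N_0:=\frac N{n_0\ell_2^2}.
\end{equation}
Here $|\alpha_m|\leq m^{-1/2}$, $|\beta_n|\leq n^{-1/2}$, and $\alpha$ is supported on multiples of $hn_0$. Hence $\|\alpha\|_2^2\|\beta\|_2^2\ll q^\eps/(hn_0)$. There are $O(q^\eps)$ values of $n_0$, so the sum over $\ell_1$, $\ell_2$ and $n_0$ costs only a factor $q^\eps$. We apply Proposition \ref{prop:trace}.

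The diagonal $m=n$ occurs only if $hn_0=1$. It requires $\ell n\equiv\pm a\bmod w$, and our assumption on the norms excludes $\ell n=a$. Its total contribution is
\begin{equation}\label{eq:diagonal}
\ll q^\eps\sum_{w\mid q}\frac wq\sum_{\substack{r\leq q^4,\ r\neq a\\r\equiv\pm a\bmod w}}\frac1r\ \ll\ aq^{-1+\eps},
\end{equation}
because the inner sum is $O(\log q)$ for $w\leq4a$ and $O(w^{-1}\log q)$ for $w>4a$.

For the Kloosterman terms, fix $w$, the sign, and a range $Z<c\leq2Z$ with $Z\geq q/2$. Writing $c=qt$, we have $(w,c/w)\leq(q/w)(w,t)$. Since $\sum_{t\leq y}(w,t)\leq\tau(w)y$,
\begin{equation}\label{eq:csum}
\sum_{\substack{Z<c\leq2Z\\q\mid c}}\frac{c+N_0(w,c/w)}w\ll q^\eps\,\frac{Z(Z+N_0)}{w^2}.
\end{equation}
By Remark \ref{rem:separate} and Lemma \ref{lem:single} with $r=q$, the square of the contribution of this range to \eqref{eq:bilinear} is
\begin{align}
&\ll\frac{q^{-2+\eps}}{hn_0}\,\Xi^2\Big(M_0+\frac{Z^2}q\Big)\Big(1+\frac{N_0}Z\Big)\notag\\
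&\ll\frac{q^{-2+\eps}}{hn_0}\Big(M_0+\frac{M_0N_0}q+\frac{N_0\sqrt{M_0N_0}}q\Big)\ \ll\ q^{-2+\eps}\Big(M+\frac{MN}q\Big).\label{eq:singlefinal}
\end{align}
In the second line we used $\Xi\leq1$, $\Xi Z\leq\sqrt{M_0N_0}$ and $Z\geq q/2$, and then $N\leq M$. Summing over $w$ and the $O(\log q)$ ranges of $c$ completes the proof.
\end{proof}

\begin{corollary}\label{cor:product}
Let $P$ be a product of at most $9$ Hecke polynomials with coefficients $O(q^\eps)$ and lengths at most $q^{1+\eps}$, the product of the lengths being at most $X\leq q^5$. Let $a$ and $h$ be as in Proposition \ref{prop:single}. If $h=1$, assume that $a^2$ is not a product of one norm of each factor. Then
\begin{equation}
\E\Big[\ov{\chi_f}(a)\frac{\lambda_f(h)}{\sqrt h}P(f)\Big]\ll aq^{O(\eps)}\bigg(\frac1{q^{1/2}}+\frac{X^{1/3}}q+\frac{X^{1/2}}{q^{3/2}}\bigg).
\end{equation}
\end{corollary}

\begin{proof}
We divide the factors into two groups. If one factor has length at least $X^{1/3}$, it forms the first group by itself. Otherwise we put factors into the first group until its length reaches $X^{1/3}$ or none remain. In both cases each group has length at most $\max(q^{1+\eps},X^{2/3})$, and Proposition \ref{prop:single} applies.
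\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:twisted}(1) and \ref{thm:every}]
Apply Lemma \ref{lem:decomp} with $Q=q/2$. To each product in \eqref{eq:decomp} we adjoin the factor $P_0(f):=\lambda_f(a^2)/a$, a Hecke polynomial of length $a^2\leq q$ whose only norm is $a^2$. Since $1$ is not a norm of $P_1$, every product of norms of $P_0,\dots,P_r$ exceeds $a^2$. Corollary \ref{cor:product}, with $h=1$ and $X=2^{20}a^2Q^\sigma$, gives
\[
\PS_q(a)\ll a^3q^\eps\big(q^{-1/2}+q^{(\sigma-3)/3}+q^{(\sigma-3)/2}\big).
\]
For $\frac32\leq\sigma<3$ the middle term dominates, which proves Theorem \ref{thm:twisted}(1). By Proposition \ref{prop:explicit},
\begin{equation}\label{eq:DtoP}
D_{1;q}(\eta)-\MT(\eta)=-\frac2{\log q}\cdot\frac{\Re\,\PS_q(1)}{\E[1]},
\end{equation}
and Theorem \ref{thm:every} follows from \eqref{eq:mass}.
\end{proof}

\section{Results for Almost All Prime Levels (Theorems \ref{thm:almost} and \ref{thm:twisted}(2))}\label{sec:almost}

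In this section $q$ runs over the primes in $(Q,2Q]$. For a Hecke polynomial $B$ with variables $(n,\ell)$, we let $B_q$ be the polynomial obtained by deleting the terms with $q\mid n$.

\begin{proposition}\label{prop:average}
Let $A$ and $B$ be Hecke polynomials of lengths $M\geq N$, with coefficients of modulus at most $1$ which do not depend on $q$. Suppose that $x:=MN$ satisfies $Q^2\leq x\leq Q^{10/3}$. Let $1\leq a<Q$, and assume that $a^2$ is not the product of a norm of $A$ and a norm of $B$. Then
\begin{equation}
\frac1Q\sum_q\Big|\E\big[\ov{\chi_f}(a)A(f)B_q(f)\big]\Big|\ll aQ^\eps\Big(1+\frac NQ\Big)\bigg(\frac{M^{1/2}}{Q^{3/2}}+\frac{x^{3/8}}{Q^{5/4}}\bigg).
\end{equation}
\end{proposition}

\begin{proof}
Put $R:=x^{3/4}Q^{-5/2}$. The assumptions on $x$ give
\begin{equation}\label{eq:R}
Q^{-1}\leq x^{1/2}Q^{-2}\leq R\leq1.
\end{equation}
We start from \eqref{eq:bilinear}, now with $h=n_0=1$. Thus $M_0=M/\ell_1^2$, $N_0=N/\ell_2^2$, and the sequences $\alpha$ and $\beta$ do not depend on $q$. In Proposition \ref{prop:trace} only $w=1$ and $w=q$ occur.

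We first dispose of three contributions, for each $q$ separately. The diagonal is $O(aQ^{-1+\eps})$ by \eqref{eq:diagonal}. For the Kloosterman terms with $w=1$, the left side of \eqref{eq:csum} is $O(Z(Z+N_0)/q)$. We therefore gain a factor $q$ in \eqref{eq:singlefinal}, and the square of this contribution is $\ll q^{-3+\eps}(M+x/q)$. For the terms with $w=q$ and $q^2\mid c$ we use Lemma \ref{lem:single} with $r=q^2$ and $Z\geq q^2/2$. The square of their contribution is
\[
\ll q^{-3+\eps}\max_Z\,\Xi^2\Big(M+\frac{Z^2}{q^2}\Big)\Big(1+\frac{qN}Z\Big)\ll q^{-3+\eps}\Big(M+\frac x{q^2}\Big)\Big(1+\frac Nq\Big).
\]
All three are acceptable, since $Q^{-2}\leq xQ^{-4}\leq R$ by \eqref{eq:R}.

There remain the terms with $w=q$ and $c=qt$, where $q\nmid t$. Fix $\ell_1$, $\ell_2$, the sign, and a range $T<t\leq2T$, and put $b=\pm\ell_1\ell_2$. Only primes $q\nmid b$ contribute. The condition $(n,q)=1$ may be dropped, as $\Kl(m,n;qt;\ov abn,q)$ vanishes when $q\mid n$. Let $\mathcal B$ be $Q^{-1}$ times the sum over $q$ of the absolute value of this part of \eqref{eq:bilinear}.

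We remove the absolute values by inserting complex numbers of modulus one, and apply Remark \ref{rem:separate} with $Z=QT$. All factors depending only on $q$ and $t$ are absorbed into $\gamma_{q,t}$. The Cauchy--Schwarz inequality in $m$ and Lemma \ref{lem:average}, with lengths $M_0$ and $N_0$, give
\begin{equation}\label{eq:B2}
\mathcal B^2\ll aQ^\eps\Big(1+\frac NQ\Big)\Xi^2\,\mathcal E,\qquad\mathcal E:=\frac{M_0}{Q^3}\Big(1+K+\delta T\big(1+KT^{-1/2}\big)\Big).
\end{equation}
Here $K=Q^2T/M_0$ and $\delta T\leq|b|N_0T/Q+\min(T,T^2/M_0)$. The minimum is at most $T^2/M_0$, and also at most $T^{3/2}M_0^{-1/2}$. Hence
\[
\mathcal E\leq\frac{M_0}{Q^3}+\frac TQ+\frac{|b|M_0N_0T}{Q^4}+\frac{|b|N_0T^{3/2}}{Q^2}+\frac{T^2}{Q^3}+\frac{T^2}{QM_0^{1/2}}.
\]
By \eqref{eq:Xi} we have $\Xi^2T^\nu\leq(\sqrt{M_0N_0}/Q)^\nu$ for $0\leq\nu\leq2$. Since $M_0N_0=x/b^2$, it follows that
\[
\Xi^2\mathcal E\leq\frac M{Q^3}+\frac{x^{1/2}}{Q^2}+\frac{x^{3/2}}{Q^5}+\frac{Nx^{3/4}}{Q^{7/2}}+\frac x{Q^5}+\frac{(xN)^{1/2}}{Q^3}.
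\]
The third term is $R^2$ and the fourth is $RN/Q$. The fifth is at most $R^2$ and the sixth is at most $R(N/Q)^{1/2}$. By \eqref{eq:R}, the whole sum is $\ll MQ^{-3}+(1+N/Q)R$. We insert this in \eqref{eq:B2}, and sum over the $O(\log Q)$ ranges of $t$ and over $\ell_1$ and $\ell_2$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:twisted}(2) and \ref{thm:almost}]
Apply Lemma \ref{lem:decomp} and adjoin $P_0(f)=\lambda_f(a^2)/a$ as in \S\ref{sec:every}. Put $x:=2^{20}a^2Q^\sigma$. The bound on $a$ gives $Q^3\leq x\leq Q^{10/3}$ for large $Q$. The weight in \eqref{eq:decomp} is $O(\log Q)$, so it is enough to show that
\begin{equation}\label{eq:goal}
\frac1Q\sum_q\Big|\E\big[\ov{\chi_f}(a)P_0(f)\cdots P_r(f)\big]\Big|\ll aQ^{O(\eps)}\frac{x^{3/8}}{Q^{5/4}}
\end{equation}
for each product, uniformly in $v$.

If some factor has length at least $Q^{1/2}$, call it $B$. Otherwise form $B$ by multiplying factors together until the length reaches $Q^{1/2}$; if this never happens, let $B$ be the whole product, regarded as having length $Q^{1/2}$. In every case $B$ has length $N\in[Q^{1/2},Y]$. The product $A$ of the other factors may be regarded as having length $M:=x/N\geq N$. As before, every product of a norm of $A$ and a norm of $B$ exceeds $a^2$. Since $x\leq Q^4$,
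\[
\frac{M^{1/2}}{Q^{3/2}}\leq\frac{x^{1/2}}{Q^{7/4}}\leq\frac{x^{3/8}}{Q^{5/4}}.
\]
Proposition \ref{prop:average} therefore gives \eqref{eq:goal} with $AB_q$ in place of $AB$.

If $N<q$, then $B_q=B$. Otherwise \eqref{eq:hecke} shows that $B-B_q=\lambda_f(q)q^{-1/2}B'$, where $B'$ is a Hecke polynomial of length $N/q$. We apply Corollary \ref{cor:product} to the product of $B'$ and the individual factors of $A$, with $h=q$ and $X=x/q$. This gives
\[
\E\big[\ov{\chi_f}(a)A(f)(B-B_q)(f)\big]\ll aQ^{O(\eps)}\bigg(\frac1{Q^{1/2}}+\frac{x^{1/3}}{Q^{4/3}}+\frac{x^{1/2}}{Q^2}\bigg)\ll aQ^{O(\eps)}\frac{x^{3/8}}{Q^{5/4}}.
\]
This proves \eqref{eq:goal}, and with it Theorem \ref{thm:twisted}(2). Theorem \ref{thm:almost} follows from \eqref{eq:DtoP} and \eqref{eq:mass}.
\end{proof}

\begin{remark}\normalfont
The limit $10/3$ is the condition $R<1$. The term $R^2$ comes from the overlap of the arcs in Step 1 of Lemma \ref{lem:average}, together with the solutions having $j=0$. A better estimate for $\mathfrak K_t$ would therefore not by itself enlarge the support.
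\end{remark}

\section{Results under GRH (Theorem \ref{thm:natural} and Corollary \ref{cor:nonvanishing})}\label{sec:proofGRH}

\begin{proof}[Proof of Theorem \ref{thm:natural}]
We remove the weights in the standard way (compare \cite{ILS}). For $f\in\F(q)$ let
\[
\mathcal Z(s,f):=\sum_{a\geq1}\frac{\lambda_f(a^2)\ov{\chi_f}(a)}{a^s}=\frac{L^{(q)}(s,\mathrm{Ad}f)}{\zeta^{(q)}(2s)},
\]
where the superscript indicates that the Euler factors at $p\mid q$ are omitted. The coefficients are real, by \eqref{eq:adjoint}. Since $|\lambda_f(p)|=1$ for $p\mid q$, a comparison of Euler factors gives $\sum_n|\lambda_f(n)|^2n^{-s}=\zeta(s)\mathcal Z(s,f)$. By Rankin--Selberg unfolding, the residue of this series at $s=1$ is $\langle f,f\rangle$ times a positive number depending only on $k$ and $q$. Hence $\omega_f\mathcal Z(1,f)$ is constant on $\F(q)$, and
\begin{equation}\label{eq:nat}
D^{\rm nat}_{1;q}(\eta)-\MT(\eta)=\frac{\E\big[\mathcal Z(1,f)(D(f;\eta)-\MT(\eta))\big]}{\E[\mathcal Z(1,f)]}.
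\end{equation}

The function $L(s,\mathrm{Ad}f)$ is entire and automorphic \cite{GJ}. Under GRH it satisfies the Lindel\"of bound \cite[\S5.7]{IK}, so $\mathcal Z(s,f)\ll(q|s|)^\eps$ for $\Re s\geq\frac34$. Let $Q<q\leq2Q$ and $U:=Q^\kappa$, with $\kappa>0$ small in terms of $\sigma$. Shifting the integral of $\mathcal Z(1+s,f)\Gamma(s)U^s$ to $\Re s=-\frac14$, we obtain
\[
\mathcal Z(1,f)=\sum_{a\leq U^2}\frac{\lambda_f(a^2)\ov{\chi_f}(a)}a\,e^{-a/U}+O(Q^\eps U^{-1/4}).
\]
By \eqref{eq:mass}, the denominator in \eqref{eq:nat} is $1+o(1)$. Under GRH we also have $D(f;\eta)\ll\log q$, because there are $O(\log(q(2+|t|)))$ zeros with $|\gamma_f-t|\leq1$. By Proposition \ref{prop:explicit}, the numerator in \eqref{eq:nat} is therefore
\[
\ll\sum_{a\leq U^2}\frac{|\PS_q(a)|}a+Q^\eps U^{-1/4}.
\]
We now apply Theorem \ref{thm:twisted}. The sum over $a$ costs a factor $U^6$, so both assertions follow if $\kappa$ is small enough.
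\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nonvanishing}]
Let $g$ be real, even, smooth and supported in $[-\frac\sigma2,\frac\sigma2]$, with $\int g=1$ and $\int g^2\leq\frac1\sigma+\frac\eps4$. Then $\eta:=\widehat g^{\,2}$ is non-negative on $\mathbb R$ and $\eta(0)=1$, while $\he=g*g$ is supported in $[-\sigma,\sigma]$ and $\he(0)=\int g^2$. Under GRH,
\[
\frac1{|\F(q)|}\sum_{f\in\F(q)}\mathrm{ord}_{s=1/2}L(s,f)\leq D^{\rm nat}_{1;q}(\eta).
\]
Part (1) follows from Theorem \ref{thm:natural} with $\sigma$ close to $3$. Part (2) follows with $\sigma$ close to $\frac{10}3$, by Markov's inequality in each dyadic range of $q$.

For (3), take $k=2$ and $q$ prime. The newforms of level $q$ form a basis of $S_2(\Gamma_1(q))$, whose dimension is $\dim J_1(q)\asymp q^2$, and all but $O(q)$ of them lie in $\F(q)$. The Jacobian is isogenous to the product of the abelian varieties $A_f$ attached to the Galois orbits of newforms, and $\dim A_f$ is the size of the orbit. If $L(\frac12,f)\neq0$, then the same holds for all conjugates of $f$ by Shimura \cite{Sh}, so that $L(A_f,1)\neq0$. By Kato's theorem \cite[Corollary 14.3]{Ka}, $A_f(\mathbb Q)$ is then finite. The product of these $A_f$ is the required quotient, and (1) and (2) bound its dimension from below.
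\end{proof}

\end{document}
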